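\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\CK}{\mathcal K}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Thermodynamic formalism for Lozi maps and piecewise hyperbolic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Lozi attractor has no phase transition. For every parameter in the Misiurewicz region, every H\"older potential, whatever its size, has a unique equilibrium state. This measure has positive entropy, full support and exponential decay of correlations, and the pressure is real analytic. The same holds for every piecewise hyperbolic homeomorphism of the two-torus without wandering points.

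The result for Lozi maps fails on the boundary of the parameter region, where a quadratic potential has a freezing transition.
\end{abstract}

\noindent{\bf\small AMSC:} 37D35; 37D45; 37A25; 37E30; 37B45.

\section{Introduction and statement of results}

\subsection{Background}

On a mixing uniformly hyperbolic attractor, every H\"older potential has exactly one equilibrium state, this measure mixes exponentially fast, and the pressure is analytic (see \cite{bowen}). The simplest attractors that escape this theory are hyperbolic away from a singular curve. Pesin \cite{pesin} gathered them into one class, which contains the return map of the geometric Lorenz flow and the Lozi map \cite{lozi,mis}. The singular curve breaks the invariant manifolds into arbitrarily short pieces, and in general there is no finite Markov partition.

The physical measures of these maps are well understood \cite{collet-levy,young98,demers-liverani,baladi-gouezel}. There are also results on measures of maximal entropy. Buzzi \cite{buzzi09} proved that a piecewise affine surface homeomorphism with positive entropy has finitely many ergodic ones. Demers \cite{demers} obtained uniqueness and exponential mixing for mixing piecewise hyperbolic maps that preserve a smooth measure, and Climenhaga and Day \cite{climenhaga-day} obtained uniqueness for all finite horizon Sinai billiard maps.

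For other potentials, the known results restrict either the measures or the potential. For two-dimensional Lorenz maps, Leplaideur and Pinheiro \cite{LP} call a measure \emph{good} if almost every point has an unstable leaf, and they show that at most one good measure maximizes the free energy among good measures. The coding of Lima and Matheus \cite{lima-matheus} sees only measures for which the logarithm of the distance to the singular set is integrable. The results for Lorenz flows \cite{PYY} and for billiards \cite{carrand} assume that the pressure exceeds what the singularities can carry.

These restrictions keep out of the competition the measures that follow the singular set very closely. Such a measure may maximize the integral of the potential, and it could then be an equilibrium state at low temperature, even with zero entropy. Whether this happens is the question discussed in the appendix of \cite{LP}. It does not happen for transitive continuous piecewise monotone interval maps with positive entropy \cite{buzzi04}, nor for several other one-dimensional systems \cite{li-rivera,climenhaga-cyr}. We know of no such result for a class of two-dimensional maps in which both invariant foliations are broken.

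\bigskip
We show that it does not happen for Lozi attractors, nor for piecewise hyperbolic homeomorphisms of the torus without wandering points. For these systems we recover the conclusions of the uniformly hyperbolic theory for all H\"older potentials. We make no assumption on the recurrence of the singular set.

The proof has two parts. First, a point without invariant manifolds still lies on a stable and an unstable \emph{continuum} of definite size. With some plane topology, these continua allow us to leave a typical orbit of a given measure, and to come back to it, at bounded cost. Hence the pressure is larger than every average of the potential. Second, this gap forces every equilibrium state onto a first-return Markov structure with exponential tails.

Several ingredients come from earlier work. The bound on multiplicity is an observation of Newhouse reported in \cite{buzzi09}. Stable and unstable continua go back to Lewowicz, Hiraide and Kato (see \cite{kato,artigue}), and Lemma \ref{lem-continua} is a quantitative form of their results. Gluing orbits through growing connected sets is the idea of Blokh's theorem on specification (see \cite{buzzi97}), and it is known that gluing at bounded cost produces a pressure gap (see \cite{climenhaga-cyr}). That shadowing the singular set costs entropy is the principle behind Hofbauer's tower \cite{hofbauer}. Our return times are a symbolic version of Young's condition of slow approach \cite{young98}. Plane topology was used to obtain homoclinic relations for smooth diffeomorphisms in \cite{BCS}.

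\subsection{Settings}

Let $M$ be $\R^2$ or $\T^2$. A homeomorphism $f$ of $M$ is \emph{piecewise hyperbolic} if it satisfies the following conditions.

\begin{enumerate}
\item[(H1)] There is a locally finite graph $S\subset M$, whose edges are compact $C^1$ arcs, such that on each component of $M\setminus S$ the map $f$ coincides with a $C^1$ local diffeomorphism defined near the closure of that component. These maps are the \emph{branches} of $f$.

\item[(H2)] There is a continuous splitting $\R^2=E_1(x)\oplus E_2(x)$, with continuous norms on both factors, with the following property. Put $|v|_x=\max(|v_1|,|v_2|)$, $\CC^u=\{|v_2|\le|v_1|\}$ and $\CC^s=\{|v_1|\le|v_2|\}$. For every branch $g$, on the closure of its component, $Dg$ sends nonzero vectors of $\CC^u$ to longer vectors in the interior of $\CC^u$, and $(Dg)^{-1}$ does the same for $\CC^s$.

\item[(H3)] Either the edges and the branches are real analytic, or the edges of $S$ are tangent to the interior of $\CC^s$ and their images are tangent to the interior of $\CC^u$.
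\end{enumerate}

In particular, every piecewise affine homeomorphism satisfying (H2) belongs to this class, whatever the position of its edges.

An \emph{attractor} is a nonempty compact set $\Lambda=f(\Lambda)$ having a neighborhood $U$ with $\bigcap_{n\ge0}f^n(U)=\Lambda$. The case $\Lambda=\T^2$ is allowed. For a H\"older function $\ph:\Lambda\to\R$ we set
$$\CP(\ph)=\sup_\mu\Big\{h_\mu(f)+\int\ph\,d\mu\Big\},\qquad \CQ(\ph)=\max_\mu\int\ph\,d\mu,$$
where $\mu$ ranges over the invariant probabilities on $\Lambda$. An \emph{equilibrium state} is a measure realizing $\CP(\ph)$. Our first result deals with potentials that have a pressure gap.

\medskip\noindent
{\bf Theorem A. }{\it Let $\Lambda$ be a topologically mixing attractor of a piecewise hyperbolic homeomorphism, and let $\ph$ be a H\"older potential with $\CP(\ph)>\CQ(\ph)$. Then $\ph$ has a unique equilibrium state. This measure has positive entropy, its support is $\Lambda$, and it has exponential decay of correlations for H\"older observables. For every H\"older function $\psi$, the map $t\mapsto\CP(\ph+t\psi)$ is real analytic near $0$.}

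\medskip
The next two theorems, which are our main results, remove the assumption on the potential.

\medskip\noindent
{\bf Theorem B. }{\it Let $f$ be a piecewise hyperbolic homeomorphism of $\T^2$ without wandering points. Then $f$ is topologically mixing, and every H\"older potential satisfies $\CP(\ph)>\CQ(\ph)$. Hence the conclusions of Theorem A hold for every H\"older potential, and $t\mapsto\CP(\ph+t\psi)$ is analytic on $\R$.}

\medskip
This applies whenever $f$ preserves area. An example is $f(x,y)=(h(x)-y,x)$, where $h$ is any continuous piecewise $C^1$ map of the circle with $|h'|>2$. The choice $h(x)=2x+k\dist(x,\Z)$, with $k>4$, gives the piecewise linear standard map.

\medskip
We write the Lozi map, after rescaling the second coordinate, as
$$f(x,y)=(1-a|x|+by,\ x).$$
It is piecewise hyperbolic for $a>1+|b|$, $b\neq0$, with $E_1$ horizontal and $E_2$ vertical. The \emph{Misiurewicz region} is
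\begin{equation}\label{eq-region}
b>0,\qquad a\sqrt2>b+2,\qquad 2a+b<4 .
\end{equation}
For these parameters, the closure $\Lambda$ of the unstable manifold of the fixed point $p$ in $\{x>0\}$ is a topologically mixing attractor \cite{mis,mis-stimac}.

\medskip\noindent
{\bf Theorem C. }{\it For every $(a,b)$ satisfying \eqref{eq-region}, every H\"older potential on the Lozi attractor satisfies $\CP(\ph)>\CQ(\ph)$. Hence the conclusions of Theorem A hold for every H\"older potential, and $t\mapsto\CP(\ph+t\psi)$ is analytic on $\R$.}

\medskip
This is not a consequence of (H1)--(H3) alone, and the last inequality in \eqref{eq-region} is sharp.

\medskip\noindent
{\bf Theorem D. }{\it Assume $b>0$, $a\sqrt2>b+2$ and $2a+b=4$. Then the closure $\Lambda$ of $W^u(p)$ contains the other fixed point $p'=(x',x')$. For $\ph(x,y)=-(x-x')^2$ there is $t_c>0$ such that $t\mapsto\CP(t\ph)$ is not differentiable at $t_c$, and such that $\delta_{p'}$ is the only equilibrium state of $t\ph$ for $t>t_c$.}

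\medskip
Continuity of $f$ and of $\ph$ is essential in the proofs of Theorems B and C. They say nothing about discontinuous maps such as those of \cite{LP}, or about the geometric potential, which is discontinuous.

\subsection{Plan of the paper}

In Section \ref{sec-continua} we code the dynamics and study stable and unstable continua. In Section \ref{sec-induced} we define good measures and the induced sub-system, and we prove that a pressure gap makes every equilibrium state good. Theorem A is proved in Section \ref{sec-A}. In Section \ref{sec-BC} we establish the pressure gap and prove Theorems B and C. The appendix contains the proof of Theorem D.

\section{Coding, stable and unstable continua}\label{sec-continua}

In Sections \ref{sec-continua} to \ref{sec-BC}, $\Lambda$ is an attractor of a piecewise hyperbolic homeomorphism. Mixing is used only where this is stated. We work in a compact neighborhood of $\Lambda$, on which $f$ and $f^{-1}$ are $L$-Lipschitz. We write $A\lesssim B$ when $A$ is at most a constant times $B$, and $S_n\ph$ for Birkhoff sums.

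\subsection{Cells and coding}

By (H2) and uniform continuity, there are $\lambda\in(1,L]$, $\rho_*>0$ and continuous closed cone fields $\CK^u,\CK^s$, inside the interiors of $\CC^u,\CC^s$, with the following property. Let $g$ be a branch, and let $x,y$ be $\rho_*$-close to a point of $\Lambda$ in the closure of its component. Then, in the norms of (H2),
\begin{equation}\label{eq-chords}
\begin{aligned}
y-x\in\CC^u&\ \Longrightarrow\ gy-gx\in\CK^u\ \text{ and }\ |gy-gx|\ge\lambda|y-x|,\\
gy-gx\in\CC^s&\ \Longrightarrow\ y-x\in\CK^s\ \text{ and }\ |y-x|\ge\lambda|gy-gx|.
\end{aligned}
\end{equation}

We enlarge $S$ so that the components of $M\setminus S$ near $\Lambda$ have diameter less than some $\eps_0\ll\rho_*$. In the analytic case we add a fine grid. In the other case we add the boundaries of finitely many small parallelograms, in general position, which cover a neighborhood of $\Lambda$. Their sides are taken just inside $\CC^s$, next to its two boundary lines, so that their images lie in the interior of $\CC^u$. In both cases (H1)--(H3) are preserved.

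The components of $M\setminus S$ are now called \emph{cells}, and $g_c$ is the branch on the cell $c$. The \emph{cylinder} of a word $w=w_0\dots w_{n-1}$ of cells is the open set $[w]=\bigcap_kf^{-k}(w_k)$.

\begin{lemma}\label{lem-mult}
There is $K$ such that for every $N\geq 1$ there is $\delta_N>0$ with the following property: every ball of radius $\delta_N$ centered on $\Lambda$ meets at most $KN$ cylinders of length $N$.
\end{lemma}

\begin{proof}
Let $K\ge2$ bound the valence of $S$ near $\Lambda$, and let $z\in\Lambda$. Since $f$ is a homeomorphism, the germ of $f^{-k}S$ at $z$ consists of at most $K$ arcs issuing from $z$. We claim that any two such arcs, for $0\le k<N$, either coincide near $z$ or meet only at $z$.

In the analytic case the arcs are analytic, and the claim is clear. In the other case they are tangent to the interior of $\CC^s$. This follows by induction, because such an arc is transverse to $f(S)$, so that a short initial piece of it is pulled back by a single branch. For $j<k$, the map $f^{j+1}$ sends the arcs of $f^{-j}S$ and of $f^{-k}S$ to transverse arcs, which proves the claim.

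These arcs therefore cut a neighborhood of $z$ into at most $KN$ sectors, each contained in one cylinder. We conclude by compactness of $\Lambda$.
\end{proof}

Our alphabet is the finite set of cells whose closure meets $\Lambda$. A \emph{formal orbit} with itinerary $\om=(\om_k)$ is a sequence $x_{k+1}=g_{\om_k}(x_k)$ with $\dist(x_k,\om_k)\le\rho_*/2$. By \eqref{eq-chords}, two formal orbits with the same itinerary on $[-n,n)$ satisfy
\begin{equation}\label{eq-twopoints}
|x_0-y_0|\lesssim\lambda^{-n}\max\big(|x_{-n}-y_{-n}|,|x_n-y_n|\big).
\end{equation}

Let $\Sigma$ be the subshift of finite type in which $c'$ may follow $c$ when $f(\overline c\cap\Lambda)$ meets $\overline{c'}$, and let $\sigma$ be the shift. If $w=Dg\,v\neq0$, then (H2) gives $\max(|v_1|,|w_2|)<\max(|v_2|,|w_1|)$. This is the estimate used in the contraction proof of the shadowing lemma, which therefore applies to sequences of branches. So every $\om\in\Sigma$ is the itinerary of a unique formal orbit $(x_k)$, and $\dist(x_k,\om_k)\lesssim\eps_0$. We set $\pi(\om)=x_0$. By \eqref{eq-twopoints}, $\pi$ is H\"older.

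Let $X\subset\Sigma$ be the set of sequences all of whose subwords $w$ satisfy $\overline{[w]}\cap\Lambda\ne\emptyset$. For $\om\in X$ the formal orbit is an orbit of $f$ in $\Lambda$, and $\pi(\om)\in\overline{[\om_{[0,n)}]}$ for all $n$. Every point of $\Lambda$ lies in the closure of a cylinder of each length. Hence $\pi:X\to\Lambda$ is a factor map.

We shall use Lemma \ref{lem-mult} in the following form. If $E\subset\Lambda$ and $\diam f^kE<\delta_N$ for $0\le k<n$, then
\begin{equation}\label{eq-count}
\#\{\om_{[0,n)}:\ \om\in X,\ \pi(\om)\in E\}\le(KN)^{n/N+1}.
\end{equation}
In particular the fibers of $\pi|_X$ have zero entropy, so $\pi$ preserves the entropy of every invariant measure on $X$ \cite{ledrappier-walters}. Consequently $\ph$ and $\ph\circ\pi|_X$ have the same $\CP$ and the same $\CQ$. Equilibrium states exist on the subshift $X$, and those of $\Lambda$ are exactly their projections.

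\subsection{Stable and unstable continua}

A continuum is a compact connected set. We use three classical facts \cite{nadler}. The subcontinua of a compact set form a compact space for the Hausdorff distance. A continuum that crosses an annulus, or leaves a closed set, contains a subcontinuum that does so without going further. Each point of a continuum is joined to the whole continuum by a continuous increasing family of subcontinua.

A set is \emph{small} if its diameter is at most $\rho_0$ and it lies in the closed $\rho_0$-neighborhood of $\Lambda$. The number $\rho_0$ is given by the next lemma, and this neighborhood is taken inside $U$.

\begin{lemma}\label{lem-expand}
There is $N_0$ such that, for all sufficiently small $\rho_0$, every small continuum $C$ satisfies
$$\max(\diam f^{N_0}C,\diam f^{-N_0}C)\ge2\diam C.$$
If $C$ is a small segment parallel to $E_1(x)$ for some $x\in C$, then $\diam f^{N_0}C\ge2\diam C$. The same holds for $E_2$ and $f^{-N_0}$.
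\end{lemma}

\begin{proof}
Fix $N$ and take $\rho_0$ small. By Lemma \ref{lem-mult} applied to $f^{-N}C$, the set $C$ is covered by $2KN$ compact sets, in each of which all points have a common itinerary on $[-N,N)$. Since $C$ is connected, one of them has diameter at least $\diam C/(2KN)$. By \eqref{eq-twopoints}, the diameter of $f^NC$ or of $f^{-N}C$ is $\gtrsim\lambda^N\diam C/N$. For a segment, \eqref{eq-chords} tells which of the two it is. Take $N_0=N$ large.
\end{proof}

\begin{definition}
A continuum $C$ is a $u$-continuum if $f^{-k}C$ is small for all $k\ge0$. It is an $s$-continuum if $f^kC$ is small for all $k\ge0$.
\end{definition}

Both classes are closed under taking subcontinua and Hausdorff limits. Since $\Lambda$ is an attractor, $u$-continua are contained in $\Lambda$.

\begin{lemma}\label{lem-continua}
There are $c_0\ge1$ and $\theta<1$ with the following properties. Put $\rho_1=\rho_0/c_0$, and call a continuum \emph{long} if its diameter is at least $\rho_1$.
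\begin{enumerate}
\item[(a)] Let $C$ be a continuum such that $f^kC$ is small for $0\le k\le n$. Then, for these $k$,
$$\diam f^kC\le c_0\max(\theta^k\diam C,\ \theta^{n-k}\diam f^nC).$$
In particular, $\diam f^{-k}C\le c_0\theta^k\diam C$ for a $u$-continuum, and $\diam f^kD\le c_0\theta^k\diam D$ for an $s$-continuum.
\item[(b)] Every point of $\Lambda$ lies in a long $u$-continuum and in a long $s$-continuum.
\item[(c)] For $\rho>0$ there is $n(\rho)$ with the following property. If $C$ is a $u$-continuum of diameter at least $\rho$, if $x\in C$ and if $n\ge n(\rho)$, then $f^nC$ contains a long $u$-continuum through $f^nx$. The same holds, with $f^{-n}$, for $s$-continua contained in $\Lambda$.
\item[(d)] For $d>0$ there is $\eta>0$ such that no $s$-continuum of diameter at least $d$ lies in the $\eta$-neighborhood of the union of two $u$-continua. The same holds with $s$ and $u$ exchanged.
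\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $d_j=\diam f^{jN_0}C$. By Lemma \ref{lem-expand}, each interior term has a neighbor at least twice as large. Once $d_{j+1}\ge2d_j>0$, the sequence keeps doubling to the right, and symmetrically to the left. This gives the bound at multiples of $N_0$, and the Lipschitz bound gives it at the other times.

(b) Let $z\in\Lambda$. Take a segment $I_n$ through $f^{-n}z$ in the direction $E_1$, and choose its length so that $\max_{0\le k\le n}\diam f^kI_n=\rho_0$. The diameters double every $N_0$ steps from the start. So $\diam f^nI_n\ge\rho_1$, after enlarging $c_0$. Any Hausdorff limit of $f^nI_n$ is a long $u$-continuum through $z$. The stable case is symmetric.

(c) Let $(C_t)$ be a continuous increasing family of continua from $\{x\}$ to $C$, and consider $\max_{0\le k\le n}\diam f^kC_t$. If this stays below $\rho_0$, then $f^nC$ is a $u$-continuum, and (a) gives $\rho\le c_0\theta^n\rho_0$. This is false for large $n$. So the maximum equals $\rho_0$ for some $t$. Then $f^nC_t$ is a $u$-continuum, and it is long by (a).

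(d) Otherwise, in the limit, a nondegenerate $s$-continuum $D$ lies in the union of two $u$-continua. Then $D\subset\Lambda$, and $\diam f^kD\to0$ as $k\to\pm\infty$. A tiny nondegenerate subcontinuum of $D$ then has all its iterates small, which contradicts (a).
\end{proof}

By (b), $\Lambda$ is not a point. Decreasing $\rho_0$, we assume from now on that $\diam\Lambda>12\rho_0$.

\subsection{Fences}

\begin{lemma}\label{lem-fence}
For $\rho>0$ there are $n_1$ and $\eta_1>0$ with the following property. For every $u$-continuum $C$ of diameter at least $\rho$ there is $y\in f^{n_1}C$ such that every long $s$-continuum meeting $B(y,\eta_1)$ meets $f^{n_1}C$.

The same holds with $s$ and $u$ exchanged and with $f^{-n_1}$, for $s$-continua contained in $\Lambda$.
\end{lemma}

\begin{proof}
Let $m$ be a large integer, independent of $C$. Using concentric annuli, we find in $C$ $m$ subcontinua whose diameters and mutual distances are at least $\rho/2m$. By Lemma \ref{lem-continua}(c), with $n_1=n(\rho/2m)$, the set $f^{n_1}C$ contains $m$ long $u$-continua. Their mutual distances are at least some $\eta_1\le\rho_1/100$ depending only on $\rho$ and $m$.

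A number $m'\gtrsim m$ of them meet a common ball $B(z,\rho_1/10)$. They contain continua $C_1,\dots,C_{m'}$ that lie in the annulus
$$A=\{\rho_1/10\le|x-z|\le4\rho_1/10\}$$
and meet both of its boundary circles. Choose $y_j\in C_j$ with $|y_j-z|=\rho_1/4$.

Remove any subfamily of the $C_j$ from the interior of $A$, and let $W$ be a component of what remains. The boundary of $W$ in the interior of $A$ meets at most two members of the subfamily. Indeed, three members would each be accessible from $W$ and from both components of the complement of $A$. This would give a planar copy of the graph $K_{3,3}$.

Let $G_i$ be the component of $y_i$ in $\operatorname{int}A\setminus\bigcup_{j\ne i}C_j$. A point of $C_j$ can only belong to $G_j$. If another point belongs to $G_i$, then its component in $\operatorname{int}A\setminus\bigcup_jC_j$ has a boundary point on $C_i$ in the interior of $A$. So no point belongs to three of the $G_i$, and some $G_i$ has area at most $2\operatorname{area}(A)/m'$.

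Let $\eta<\rho_1/20$ be given by Lemma \ref{lem-continua}(d) for $d=\rho_1/20$. If $m$ is large, every point of this $G_i$ is within $\eta$ of $\partial G_i$. Moreover, $\partial G_i$ lies in the union of $\partial A$ and of two of the $C_j$.

Suppose that a long $s$-continuum contains a point $x\in B(y_i,\eta_1)\subset G_i$ and misses $f^{n_1}C$. It has a subcontinuum through $x$, of diameter at least $\rho_1/20$, inside $\overline B(x,\rho_1/20)$. This subcontinuum lies in $G_i$, at distance more than $\eta$ from $\partial A$. So it lies in the $\eta$-neighborhood of two $u$-continua, a contradiction. Thus $y=y_i$ works. The second statement has the same proof.
\end{proof}

\begin{proposition}\label{prop-dense}
Assume that $\Lambda$ is mixing. Let $O$ be an open set meeting $\Lambda$, and let $\rho>0$. There is $N$ such that, for every $u$-continuum $C$ of diameter at least $\rho$ and every $n\ge N$, the set $f^nC$ contains a long $u$-continuum meeting $O$.
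\end{proposition}

\begin{proof}
Take $z\in\Lambda$ and $\eps>0$ with $B(z,2\eps)\subset O$. Let $n_1,\eta_1$ and $y$ be given by Lemma \ref{lem-fence}. By mixing and compactness, for all $k$ larger than a number independent of $y$, some $x\in\Lambda\cap B(y,\eta_1)$ satisfies $f^kx\in B(z,\eps)$. A long $s$-continuum through $x$ meets $f^{n_1}C$. So $f^{n_1+k}C$ meets $O$ as soon as $c_0\theta^k\rho_0<\eps$. Now apply Lemma \ref{lem-continua}(c).
\end{proof}

\begin{definition}
A compact set $D$ is a \emph{fence} if there is an open set $O$ meeting $\Lambda$ such that every long $u$-continuum meeting $O$ meets $D$.
\end{definition}

On a mixing attractor, the iterates of every long $u$-continuum therefore meet a given fence, from a uniform time on.

\section{Good measures and induced sub-system}\label{sec-induced}

In this section $\ph$ is H\"older, we write $\CP=\CP(\ph)$ and $\CQ=\CQ(\ph)$, and we assume $\CP>\CQ$. We work on $X$ and write $\ph$ for $\ph\circ\pi$. Mixing is not used.

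\subsection{Regular times}

For $\om\in\Sigma$, let $r(\om)$ be the least $n\ge0$ such that $\pi(\om')$ lies in the open cell $\om_0$ for every $\om'\in\Sigma$ agreeing with $\om$ on $[-n,n]$. If there is no such $n$, put $r(\om)=\infty$. We write $r_i=r(\sigma^i\om)$. This function has three properties.

\begin{enumerate}
\item[(R1)] Whether $r(\om)=n$ depends only on $\om_{[-n,n]}$.
\item[(R2)] If all the $r_i$ are finite, then $\om\in X$. Indeed, the formal orbit is then an orbit of $f$ which stays in the open cells, hence in $U$, hence in $\Lambda$.
\item[(R3)] If $\om\in X$, then $\dist(\pi\om,S)\lesssim\lambda^{-r(\om)}$. Indeed, $\pi\om\in\overline{\om_0}$, and for $n<r(\om)$ formula \eqref{eq-twopoints} gives a point outside $\om_0$ at distance $\lesssim\lambda^{-n}$ from $\pi\om$.
\end{enumerate}

\begin{definition}
Let $R\ge1$. A time $k$ is \emph{$R$-regular} for $\om\in X$ if $r_i\le|i-k|+R$ for all $i\in\Z$. An ergodic measure on $X$ is \emph{$R$-good} if time $0$ is $R$-regular with positive probability.
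\end{definition}

\subsection{Key estimate}

The cones $\CK^u$ and $\CK^s$ meet only at $0$. So we can cut the part of $S$ near $\Lambda$ into finitely many short arcs of two types. The chords of a \emph{steep} arc make a definite angle with $\CK^u$ at all nearby points, and those of a \emph{flat} arc make a definite angle with $\CK^s$. We give $\om\in X$ the type of the arc nearest to $\pi\om$, breaking ties by a fixed order. Put $c=\log\lambda/(2\log L)$.

\begin{lemma}\label{lem-shadow}
Let $\eta>0$, let $t$ be large enough in terms of $\eta$, and put $m=\lfloor ct\rfloor$. The steep sequences $\om\in X$ with $r(\om)\ge t$ and with prescribed $\om_{(-\infty,0)}$ give at most $e^{\eta m}$ words $\om_{[0,m)}$. The flat sequences with $r(\om)\ge t$ and with prescribed $\om_{[0,\infty)}$ give at most $e^{\eta m}$ words $\om_{[-m,0)}$.
\end{lemma}

\begin{proof}
Let $(x_k)$ and $(y_k)$ be the orbits of two sequences with the same past. The vector $y_{-1}-x_{-1}$ lies in $\CC^u$, since otherwise it would grow forever in backward time. So $y_0-x_0\in\CK^u$. If both sequences have $r\ge t$ and the same nearest steep arc, then (R3) and transversality give
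$$|y_0-x_0|\lesssim\lambda^{-t}\le L^{-2m}.$$
The points $\pi\om$ under consideration thus lie in a bounded number of sets whose first $m$ iterates have diameter $\lesssim L^{-m}$. Apply \eqref{eq-count}, with $N$ such that $\log(KN)<\eta N/2$. The flat case is symmetric.
\end{proof}

For a word $w$ of $X$ of length $n$, let $Z(w)$ be the supremum of $e^{S_n\ph(\om)}$ over the $\om\in X$ with $\om_{[0,n)}=w$. We have $Z(vw)\le Z(v)Z(w)$. For each $\eta>0$ there is $c_\eta\ge1$ such that
\begin{equation}\label{eq-Z}
\sum_{|w|=n}Z(w)\le c_\eta e^{(\CP+\eta)n},\qquad \max_{|w|=n}Z(w)\le c_\eta e^{(\CQ+\eta)n}.
\end{equation}

We say that $\om\in X$ is \emph{steeply $(n,R)$-shadowed} if at least $n/3$ integers are covered by intervals $[i-t,i+t]\subset[0,n)$ such that $R\le t\le r_i$ and $\sigma^i\om$ is steep. We define \emph{flatly $(n,R)$-shadowed} in the same way.

\begin{proposition}\label{prop-key}
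There are $\delta>0$ and $R_0$ such that, uniformly in the left-infinite word $\xi$,
$$\sum Z(w)\lesssim e^{(\CP-\delta)n}.$$
The sum is over the words $w=\om_{[0,n)}$ of the steeply $(n,R_0)$-shadowed sequences with $\om_{(-\infty,0)}=\xi$. The same bound holds for flatly shadowed sequences with prescribed $\om_{[n,\infty)}$.
\end{proposition}

\begin{proof}
Let $\eta=c(\CP-\CQ)/200$, and let $R_0$ be large. From a finite family of intervals one can extract a disjoint subfamily covering half of the union. So each steeply shadowed sequence admits a disjoint family of at most $n/R_0$ intervals $[i-t,i+t]$ as above, covering at least $n/6$ integers. For $R_0$ large, there are $\lesssim e^{\eta n}$ possible families.

Fix one family, and consider the blocks $[i,i+\lfloor ct\rfloor)$. Their total length is at least $cn/36$. We sum over the words from left to right. By Lemma \ref{lem-shadow} and \eqref{eq-Z}, a block of length $m$ contributes a factor at most $c_\eta e^{(\CQ+2\eta)m}$, whatever precedes it. A gap of length $\ell$ between blocks contributes at most $c_\eta e^{(\CP+\eta)\ell}$. The total over all families is therefore
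$$\lesssim e^{\eta n}\,c_\eta^{2n/R_0}\exp\Big((\CP+2\eta)n-(\CP-\CQ)\frac{cn}{36}\Big).$$
If $c_\eta^{2/R_0}\le e^\eta$, the claim follows with $\delta=c(\CP-\CQ)(\frac1{36}-\frac1{50})$. In the flat case we use the blocks $[i-\lfloor ct\rfloor,i)$ and sum from right to left.
\end{proof}

\begin{proposition}\label{prop-good}
Every ergodic equilibrium state $\mu$ on $X$ is $R_0$-good.
\end{proposition}

\begin{proof}
Otherwise, almost surely $r_i>|i|+R_0$ for some $i$. Then there are $T$ and a type, say steep, such that with probability more than $2/5$ there is $i$ with $|i|\le T$, $r_i>|i|+R_0$ and $\sigma^i\om$ steep. When $\sigma^l\om$ has this property, $l$ is covered by the interval of center $l+i$ and radius $|i|+R_0$. By the ergodic theorem, the set $E_n$ of steeply $(n,R_0)$-shadowed sequences satisfies $\mu(E_n)\to1$.

We have $nh_\mu=H_\mu(\om_{[0,n)}\mid\om_{(-\infty,0)})$. Condition also on $E_n$ and its complement, and use the inequality $\sum p_w\log(Z(w)/p_w)\le\log\sum Z(w)$. This gives
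$$n\CP=nh_\mu+\int S_n\ph\,d\mu\le O(1)+\mu(E_n)(\CP-\delta)n+(1-\mu(E_n))\log\sum_{|w|=n}Z(w).$$
Dividing by $n$ yields $\CP\le\CP-\delta$, which is absurd. In the flat case we condition on $\om_{[n,\infty)}$ instead.
\end{proof}

\subsection{The induced sub-system}

Fix $R\ge R_0$. We define a directed graph $\CG_R$. Its vertices are the words of $X$ of length $2R+1$. Whenever $0$ and $n\ge1$ are consecutive $R$-regular times of some $\om\in X$, the word $e=\om_{[-R,n+R]}$ is an edge from $\om_{[-R,R]}$ to $\om_{[n-R,n+R]}$. Its \emph{duration} is $\tau(e)=n$. There are finitely many vertices and at most countably many edges. A bi-infinite path defines a sequence of $\Sigma$, by overlapping consecutive edges along their common vertex.

\begin{lemma}[Markov property]\label{lem-markov}
The sequence defined by a bi-infinite path belongs to $X$, and its $R$-regular times are exactly the junctions between edges.
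\end{lemma}

\begin{proof}
Let $e=\om_{[-R,n+R]}$ be an edge. For $0\le i\le n$ we have $r_i\le\min(i,n-i)+R$. By (R1), these $r_i$ are the same for every sequence containing $e$ at that place. So the sequence of a path belongs to $X$ by (R2), and its junctions are regular.

If $0<l<n$, then $l$ is not regular for $\om$, so $r_i>|i-l|+R$ for some $i$. This $i$ lies in $[0,n]$, because $0$ and $n$ are regular. Hence $l$ is not regular for any sequence containing $e$ at that place.
\end{proof}

A \emph{component} is a strongly connected component of $\CG_R$ having at least one edge. An $R$-good measure is carried by the sequences of a single component $G$. Its first-return system on the set where $0$ is regular is an invariant measure on the space $\Sigma_G$ of bi-infinite paths of $G$.

\begin{lemma}[Exponential tail]\label{lem-tail}
For every component $G$, we have $\sum_{e\in G,\ \tau(e)=n}Z(e)\lesssim e^{(\CP-\delta)n}$.
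\end{lemma}

\begin{proof}
For each vertex, fix a left-infinite path ending there and a right-infinite path starting there. They extend each edge $e$ of duration $n$ to a sequence $\om\in X$. By the previous proof, every $l\in(0,n)$ lies in an interval $[i-r_i,i+r_i]\subset[-R,n+R]$ with $r_i>R$. The intervals of one of the two types cover at least $(n-1)/2$ integers. So, for $n$ large, $\sigma^{-R}\om$ is steeply or flatly $(n+2R+1,R_0)$-shadowed. The parts of $\om$ before and after $e$ belong to a finite list. Apply Proposition \ref{prop-key}.
\end{proof}

We recall the thermodynamic formalism of $\Sigma_G$, which is a finitely irreducible countable Markov shift (see \cite[Chapter 2]{MU} and \cite{sarig}). Let $\Psi:\Sigma_G\to\R$ vary by $O(\kappa^k)$, for some $\kappa<1$ and all $k\ge0$, among paths agreeing on $[-k,k]$. Assume that $\sum_e\sup_{[e]}(1+|\Psi|)e^\Psi<\infty$.

\begin{enumerate}
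\item[(G1)] The supremum $\CP_G(\Psi)$ of $h_\nu+\int\Psi\,d\nu$, over the invariant probabilities with $\int|\Psi|\,d\nu<\infty$, is finite. Exactly one measure attains it.
\item[(G2)] This measure is ergodic. It gives to each path of $k$ edges a mass uniformly comparable to $\exp(S_k\Psi-k\CP_G(\Psi))$. The Jacobian of its one-sided factor has a H\"older logarithm.
\item[(G3)] Along an affine family of such functions with an open set of parameters in $\R^2$, $\CP_G$ is real analytic. Its derivative is obtained by integrating the derivative of the family against this measure.
\end{enumerate}

As usual, the two-sided case reduces to the one-sided case by adding a bounded coboundary, and the periodic case reduces to the mixing case by passing to a power.

Let $\Phi=S_\tau\ph$ be the induced potential. The function $\Psi=\Phi-\CP\tau$ has the required regularity because $\ph$ is H\"older, and the required summability by Lemma \ref{lem-tail}. Since $\CP>\CQ$, it is integrable exactly when $\tau$ is.

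\begin{lemma}\label{lem-component}
We have $\CP_G(\Phi-\CP\tau)\le0$, with equality if and only if $G$ carries an equilibrium state of $\ph$. In that case $G$ carries only one, and its induced measure satisfies (G2).
\end{lemma}

\begin{proof}
By Lemma \ref{lem-markov}, inducing is a bijection between the invariant probabilities $\mu$ carried by $G$ and the invariant probabilities $\nu$ on $\Sigma_G$ with $\int\tau\,d\nu<\infty$. The formulas of Abramov and Kac give
$$h_\nu+\int(\Phi-\CP\tau)\,d\nu=\Big(h_\mu+\int\ph\,d\mu-\CP\Big)\int\tau\,d\nu .$$
Now apply (G1).
\end{proof}

\section{Proof of Theorem A}\label{sec-A}

We keep the notation of Section \ref{sec-induced}, and we assume that $\Lambda$ is mixing.

\subsection{Connecting horseshoes}

An ergodic equilibrium state $\mu$ has entropy at least $\CP-\CQ>0$. So the component of $\CG_{R_0}$ that carries it is not a single cycle. It contains two closed paths $\gamma_1,\gamma_2$ at some vertex, which start with different edges. The \emph{blocks} $\mathbf a=\gamma_1\gamma_2$ and $\mathbf b=\gamma_2\gamma_1$ are distinct and have the same duration $d$.

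Let $\CH\subset X$ consist of the bi-infinite concatenations of these blocks and of their shifts. We call $\CH$ a \emph{horseshoe of $\mu$}. A sequence of $\CH$ is \emph{aligned} if a block starts at time $0$. By Lemma \ref{lem-markov}, different concatenations give different aligned sequences.

The compact set $\pi(\CH)$ is disjoint from $S$. Near it, $f$ is a $C^1$ diffeomorphism, and it is a hyperbolic set. We take its local stable and unstable manifolds so short that they are $s$-continua and $u$-continua, and that their forward, respectively backward, iterates stay at a positive distance from $S$. Their points then share the forward, respectively backward, itinerary of the base point.

There is an aligned sequence whose local unstable manifold $\gamma$ has the property that
\begin{equation}\label{eq-finite}
f^k\gamma\cap S\text{ is finite for every }k\ge0 .
\end{equation}
In the second case of (H3), any of them will do, by transversality. In the analytic case, note that these manifolds are analytic and that uncountably many of them are pairwise disjoint. Each set $f^{-k}S$ contains at most countably many disjoint arcs. So we can choose $\gamma$ such that no $f^k\gamma$ shares an arc with $S$, and \eqref{eq-finite} follows.

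\begin{lemma}\label{lem-connect}
Let $\CH'$ be a horseshoe of an ergodic equilibrium state, and let $\gamma'$ be a nondegenerate subarc of $\gamma$. For every large $n$ there is $\om\in X$ with $\pi\om\in\gamma'$ and $\sup_ir_i<\infty$, such that $\om$ has the past of an aligned sequence of $\CH$ and $\sigma^n\om$ has the future of an aligned sequence of $\CH'$.
\end{lemma}

\begin{proof}
Let $q$ be the periodic point obtained by repeating one block of $\CH'$. The aligned sequences of $\CH'$ with the same past as $q$, and close to it, project to a Cantor subset of $W^u_{loc}(q)$. The local stable manifolds of these points are pairwise disjoint, because their itineraries differ. They form a continuous family of graphs, which we call \emph{leaves}, crossing a small box around $q$ from bottom to top.

Let $x$ be a point of this Cantor set which is accumulated on both sides. Take two leaves very close to the leaf of $x$, one on each side. They bound a thin strip. Take a ball $O$ around $x$ so small that, within the strip, infinitely many leaves separate it from each side.

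A long $u$-continuum meeting $O$ has a subcontinuum in the strip that joins $O$ to the boundary of the strip. By Lemma \ref{lem-continua}(d), this subcontinuum cannot reach the top or the bottom if the strip is thin enough. So it reaches a side, and it meets infinitely many leaves.

By Proposition \ref{prop-dense}, $f^n\gamma'$ meets infinitely many leaves for every large $n$. By \eqref{eq-finite}, one of the corresponding points of $\gamma'$ avoids $S$ between the times $0$ and $n$. Its whole orbit stays at a positive distance from $S$. Its itinerary $\om$ has bounded $r_i$ by (R3).
\end{proof}

\subsection{Uniqueness and support}

Let $\CH$ be a horseshoe of $\mu$, and let $R\ge R_0$ bound $r$ on $\CH$. Every time is then $R$-regular for every sequence of $\CH$. Since $\CH$ is transitive, its words of length $2R+1$ are vertices of a single component of $\CG_R$.

This component carries $\mu$. Indeed, by (G2), a $\mu$-typical sequence contains every finite path of the component of $\CG_{R_0}$ that carries $\mu$. So it shows a vertex of $\CH$ at an $R_0$-regular time, infinitely often, and such a time is also $R$-regular.

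Now let $\mu,\mu'$ be ergodic equilibrium states, with horseshoes $\CH,\CH'$. Lemma \ref{lem-connect} gives a sequence going from $\CH$ to $\CH'$ and another going back. Let $R$ bound $r$ on both horseshoes and along both sequences. These sequences are then paths of $\CG_R$, which join the two components in both directions. So $\mu$ and $\mu'$ are carried by the same component, and $\mu=\mu'$ by Lemma \ref{lem-component}. The ergodic components of an equilibrium state are equilibrium states. Hence $\mu$ is the only equilibrium state on $X$, and $\pi_*\mu$ is the only one on $\Lambda$.

Let $O$ be an open set meeting $\Lambda$. By Proposition \ref{prop-dense}, some iterate of a nondegenerate subarc $\gamma'$ of $\gamma$ lies in $O$. Lemma \ref{lem-connect}, with $\CH'=\CH$, gives a sequence whose orbit visits $O$. For large $R$ it is a path in the component carrying $\mu$. By (G2), all its finite subwords have positive measure. So $\pi_*\mu(O)>0$.

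\subsection{Decay of correlations}

Apply Lemma \ref{lem-connect} with $\CH'=\CH$ and two consecutive times $n,n+1$. Take $R$ so large that both sequences are paths in the component $G$ of $\CG_R$ carrying $\mu$. Any two vertices $\om_{[-R,R]}$ of aligned sequences of $\CH$ are joined by a path whose duration is a multiple of $d$. So $G$ has closed paths of duration $d$, of duration $n$ modulo $d$, and of duration $n+1$ modulo $d$. The durations of its closed paths therefore have greatest common divisor $1$.

Fix a vertex $v$ of $G$ and induce on the visits to $v$. We get a full shift on the first-return loops at $v$, whose durations have greatest common divisor $1$. Let $\nu$ be the measure induced by $\mu$ on $\Sigma_G$.

By (G2), after any finite path, the conditional probability of reaching $v$ within a fixed number of edges is bounded below. So the number of edges of a loop has an exponential tail. By (G2) and Lemma \ref{lem-tail}, the total duration $\tau_k$ of $k$ consecutive edges satisfies $\int e^{\delta\tau_k/2}d\nu\le c_1^k$ for some constant $c_1$. A loop of duration more than $n$ either has more than $\eps n$ edges or satisfies $\tau_{\lfloor\eps n\rfloor}>n$. Taking $\eps$ small, we see that the duration of a loop has an exponential tail.

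Thus $(X,\mu)$ is a tower over a full shift, with exponential tail, with aperiodic heights, and with a one-sided Jacobian whose logarithm is H\"older. By \cite[Theorem 3]{young99}, on the one-sided tower the correlations between a bounded function and a Lipschitz function are $O(\kappa^n)$ times their norms, for some $\kappa<1$. Here the metric is $\beta^s$, for some $\beta<1$, where $s$ is the number of common loops.

Let $\psi_1,\psi_2$ be $\alpha$-H\"older on $\Lambda$. Up to an error $O(\lambda^{-\alpha k})$, each $\psi_j\circ\pi\circ\sigma^k$ is a function of $\om_{[0,2k]}$. Such a function lives on the one-sided tower and has Lipschitz norm $O(\beta^{-2k})$. So the correlation of $\psi_1$ and $\psi_2$ at time $n$ is $O(\lambda^{-\alpha k}+\beta^{-2k}\kappa^n)$. Choosing $k$ to be a small multiple of $n$ gives exponential decay.

\subsection{Analyticity}

For small $|t|$, the potential $\ph+t\psi$ still has a pressure gap. Its weights $Z(w)$ differ from those of $\ph$ by a factor at most $e^{|t|\|\psi\|_\infty|w|}$. So Proposition \ref{prop-key} holds for it with the same $R_0$ and with $\delta/2$. Its equilibrium state is therefore carried by one of the finitely many components of $\CG_{R_0}$.

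For each component put $F_G(t,z)=\CP_G(S_\tau(\ph+t\psi)-z\tau)$. By Lemma \ref{lem-tail} and (G3), this function is analytic near $(0,\CP)$, and $\partial_zF_G\le-1$. By Lemma \ref{lem-component} and uniqueness, $F_G(0,\CP)=0$ for exactly one component $G_0$, and $F_G(0,\CP)<0$ for the others. For small $|t|$, some $F_G$ vanishes at $(t,\CP(\ph+t\psi))$, and by continuity it is $F_{G_0}$. The implicit function theorem finishes the proof of Theorem A.\qed

\section{Proofs of Theorems B and C}\label{sec-BC}

\subsection{The pressure gap}

\begin{definition}
A point $z\in\Lambda$ is \emph{reachable} if there are an $s$-continuum $D\ni z$ and $k_0\ge0$ such that $D\cup f^{-1}D\cup\dots\cup f^{-k_0}D$ is a fence.
\end{definition}

By Lemma \ref{lem-fence}, we have the following criterion:
\begin{equation}\label{eq-inside}
\text{every point of a long $s$-continuum contained in $\Lambda$ is reachable.}
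\end{equation}

\begin{proposition}\label{prop-gap}
Assume that $\Lambda$ is mixing. Let $\mu$ be an ergodic measure for which almost every point is reachable. Then $\CP(\ph)>\int\ph\,d\mu$ for every H\"older potential $\ph$.
\end{proposition}

\begin{proof}
We may assume $\int\ph\,d\mu=0$. By Atkinson's theorem \cite{atkinson}, $\liminf|S_n\ph|=0$ almost everywhere. Fix a reachable point $z$ such that $S_n\ph(z)\ge-1$ for infinitely many $n$, and let $D$ and $k_0$ be as in the definition. Fix $p_1,p_2\in\Lambda$ at distance more than $12\rho_0$ from each other. Let $N$ be given by Proposition \ref{prop-dense}, with $\rho=\rho_1$, for the open set of the fence and for the two balls $B(p_i,\rho_0)$.

Given $m$, choose times $n_1<\dots<n_m$ with $S_{n_j}\ph(z)\ge-1$, $n_1\ge n(\rho_1)$ and $n_{j+1}\ge n_j+N$. We associate $m$ \emph{children} to each long $u$-continuum $C$, in three steps.

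\begin{itemize}
\item There are $w\in C$ and $t\le N+k_0$ with $f^tw\in D$. They are chosen once and for all, independently of $j$.
\item By Lemma \ref{lem-continua}(c), $f^{t+n_j}C$ contains a long $u$-continuum $B_j$ through $f^{t+n_j}w$.
\item One of the points $p_i$ is at distance more than $6\rho_0$ from $f^{n_j+N}z$. The set $f^NB_j$ contains a long $u$-continuum $C_j$ meeting $B(p_i,\rho_0)$.
\end{itemize}

The $j$-th child is $C_j$, and its duration is $T_j=t+n_j+N$. Let $x\in f^{-T_j}C_j\subset C$. Comparing both $x$ and $z$ with $w$, we get for $0\le k\le n_j$
$$|f^{t+k}x-f^kz|\le\min\big(2\rho_0,\ c_0\rho_0(\theta^k+\theta^{n_j-k})\big).$$
Since $\ph$ is H\"older, it follows that $S_{T_j}\ph(x)\ge-c_2$, where $c_2$ does not depend on $C$, $j$ or $m$.

Moreover, $f^{T_j}x$ is at distance more than $4\rho_0$ from $f^{n_j+N}z$. A point $\tilde x$ associated to a child $j'>j$ is still following $z$ at that time, so $f^{T_j}\tilde x$ is within $2\rho_0$ of $f^{n_j+N}z$. The two orbits are therefore $2\rho_0$-separated at time $T_j$.

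Start from any long $u$-continuum and repeat the construction $k$ times. We get $m^k$ orbit segments, each with Birkhoff sum at least $-kc_2$. Their durations lie between $k$ and $kT$, where $T=2N+k_0+n_m$. At least $m^k/(kT)$ of them have the same duration, and these are pairwise $2\rho_0$-separated. If $\log m>c_2$, the definition of pressure by separated sets gives
$$\CP(\ph)\ge\frac{\log m-c_2}{T}>0.\qedhere$$
\end{proof}

The maximum $\CQ(\ph)$ is attained at an ergodic measure. So, on a mixing attractor, it is enough to prove that almost every point is reachable, for every ergodic measure.

\subsection{Proof of Theorem B}

Here $\Lambda=\T^2$. By \eqref{eq-inside} and Lemma \ref{lem-continua}(b), every point is reachable. It remains to prove that $f$ is mixing. Since there are no wandering points, the points that are recurrent in both directions are dense, and they are recurrent for every power of $f$.

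\medskip
\emph{Every power $f^k$ is transitive.} Otherwise there is a nonempty open $f^k$-invariant set $V$ which is not dense. The boundary of $\overline V$ separates the torus, so it contains a nondegenerate continuum. The union $F$ of the first $k$ iterates of this boundary is compact, invariant and nowhere dense.

The set $F$ contains a nondegenerate $s$-continuum or $u$-continuum. Indeed, suppose that it contains no nondegenerate $s$-continuum. Take nondegenerate continua in $F$ with diameters tending to $0$, and iterate each of them until the last time before it ceases to be small. These times tend to infinity, and a Hausdorff limit is a $u$-continuum of diameter at least $\rho_0/L$.

By Lemmas \ref{lem-fence} and \ref{lem-continua}(b), there is then a ball in which all forward orbits, or all backward orbits, converge to $F$. This ball contains a recurrent point outside $F$, a contradiction. So, for each $k$, a residual set of points have dense forward and backward $f^k$-orbits.

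\medskip
\emph{There is a periodic saddle.} A long $u$-continuum contains two subcontinua whose diameters and mutual distance are at least $\rho_1/4$. After $n(\rho_1/4)$ iterates, each contains a long $u$-continuum again. So $f$ has positive entropy, and Section \ref{sec-induced} applies to $\ph=0$. A closed path of $\CG_{R_0}$ gives a periodic saddle $q$ whose orbit avoids $S$. Let $k$ be its period.

\medskip
\emph{Conclusion.} Apply Lemma \ref{lem-fence} to $W^u_{loc}(q)$. We get a ball whose points are all forward asymptotic to points of one fixed iterate of $W^u_{loc}(q)$. One of them has a dense forward $f^k$-orbit, so $W^u(q)=\bigcup_nf^{kn}W^u_{loc}(q)$ is dense. In the same way $W^s(q)$ is dense. By the inclination lemma at $q$, the map $f^k$ is mixing, and hence so is $f$. Theorem B now follows from Proposition \ref{prop-gap} and Theorem A.\qed

\subsection{Proof of Theorem C}\label{subsec-lozi}

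A stable continuum of the Lozi map may leave the attractor. We show that it must then cross the unstable manifold of $p$.

\subsubsection{Geometry of the attractor}

Write $a=\alpha-\beta$ and $b=\alpha\beta$, with $\alpha>\beta>0$. The right branch has eigenvalues $-\alpha$ and $\beta$, and the left branch has eigenvalues $\alpha$ and $-\beta$. Condition \eqref{eq-region} becomes
\begin{equation}\label{eq-ab}
\sqrt2<\alpha<2,\qquad 0<\beta<\sqrt2\,\frac{\alpha-\sqrt2}{\alpha+\sqrt2}.
\end{equation}
In particular $\beta<1/4$. The fixed point is $p=(x_*,x_*)$, with $x_*=1/((1+\alpha)(1-\beta))$. Its unstable line meets the horizontal axis at $Y=((1+\alpha)x_*,0)$, and $fY=((1-\alpha^2)x_*,(1+\alpha)x_*)$. The broken line
$$\Gamma^+=[p,Y]\cup[Y,f^2Y]=f^2[p,Y]$$
is an arc of $W^u(p)$. Let $\Delta$ be the triangle with vertices $Y,fY,f^2Y$. By \cite{mis} and \cite[Section 3]{mis-stimac}, $f(\Delta)\subset\Delta$ and $\Lambda=\bigcap_{n\ge0}f^n(\Delta)$.

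Put $\ell(x,y)=(x-x_*)-\beta(y-x_*)$. Then $\ell\circ f=-\alpha\ell$ on $\{x\ge0\}$, and $\ell\circ f=-\alpha\ell+2ax$ on $\{x\le0\}$. Therefore $\ell(Y)>0>\ell(fY)$, and
$$\ell(f^2Y)=x_*\big(\beta(3\alpha^2-2)-\alpha(\alpha^2-2)\big)<0.$$
The last inequality follows from \eqref{eq-ab} and from
$$\alpha(\alpha+\sqrt2)^2-\sqrt2(3\alpha^2-2)=\alpha^2(\alpha-\sqrt2)+2\alpha+2\sqrt2>0.$$

So the line $\{\ell=0\}$ meets $\Delta$ in a segment $[p,q]$, where $q$ is interior to $[Y,f^2Y]$. On $\Delta$ we have $y\ge(1-\alpha^2)x_*$, so on $[p,q]$ we have $x\ge(1-\beta\alpha^2)x_*>0$. Hence $[p,q]$, slightly extended at both ends, is contracted towards $p$ by $f$.

Let $T=\Delta\cap\{\ell\ge0\}$. This is the triangle with vertices $p,Y,q$, which was already used in \cite{mis}. Its boundary consists of $[p,q]\subset W^s(p)$ and of $\Gamma=[p,Y]\cup[Y,q]\subset W^u(p)$.

\begin{lemma}\label{lem-triangle}
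Every ergodic measure $\mu\ne\delta_p$ on $\Lambda$ charges the interior of $T$.
\end{lemma}

\begin{proof}
We have $\mu(W^s(p)\cup W^u(p))=0$, so $\mu(\partial T)=0$. If $\mu(T)=0$, almost every orbit stays in $\{\ell<0\}$. It then stays in $\{x<0\}$, because $f$ changes the sign of $\ell$ on $\{x\ge0\}$. So it is a bounded orbit of the left branch, that is, the fixed point $p'$ of that branch. But an attractor containing $p'$ would contain its unstable manifold, which includes a half-line in $\{x<0\}$. This is impossible.
\end{proof}

\subsubsection{Reachable points}

We say that a compact set \emph{blocks} an arc if, for some $\eta>0$, it meets every continuum that lies in the $\eta$-neighborhood of the arc and meets the $\eta$-balls around both endpoints. This property is preserved by homeomorphisms.

\begin{lemma}\label{lem-block}
If $D'$ blocks $\Gamma$ or $\Gamma^+$, then $f^{-k}D'\cup f^{-k-1}D'$ is a fence for large $k$.
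\end{lemma}

\begin{proof}
For large $k$, the preimages of the arc under $f^k$ and $f^{k+1}$ are two short segments $I,I'$ of the unstable line of $p$. They start at $p$ and lie on opposite sides of it. They are blocked by $f^{-k}D'$ and $f^{-k-1}D'$ respectively. Let $B$ be a small parallelogram, with sides along the eigendirections at $p$, in which $I\cup I'$ joins the midpoints of two opposite sides.

Suppose that the union is not a fence. Then there are long $u$-continua that miss it and contain points $x_j\to p$. Take subcontinua $C_j\subset B$ joining $x_j$ to $\partial B$. Any Hausdorff limit of the $C_j$ is a $u$-continuum through $p$. By Lemma \ref{lem-continua}(a), its backward iterates stay near $p$, where $f$ is affine. So it lies in $I\cup I'$.

For large $j$, the continuum $C_j$ is thus as close as we wish to $I\cup I'$, and it joins $x_j$ to the side of $B$ at the far end of $I$ or of $I'$. It has a subcontinuum that is as close as we wish to that segment and to both of its endpoints. This contradicts blocking.
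\end{proof}

The segment $[p,q]$, slightly extended at both ends, blocks $\Gamma^+$. A high iterate of it is an $s$-continuum through $p$. So $p$ is reachable, by Lemma \ref{lem-block}.

Now let $\mu\ne\delta_p$ be ergodic. By Lemma \ref{lem-triangle}, almost every $z$ lies outside $W^s(p)$ and satisfies $f^{-k}z\in\operatorname{int}T$ for infinitely many $k>0$. Let $D$ be a long $s$-continuum through such a point. It is disjoint from $W^s(p)$. If $D\subset\Lambda$, then $z$ is reachable by \eqref{eq-inside}.

Otherwise $f^{-k}D\not\subset\Delta$ for all large $k$. So, for some $k$, the continuum $D'=f^{-k}D$ contains a point $z'\in\operatorname{int}T$ and a point $z''\notin T$, and it misses $[p,q]$. We claim that $D'$ blocks $\Gamma$.

Take $\eta$ so small that the open $\eta$-neighborhood of $\partial T$ misses $z'$ and $z''$, and that the open $\eta$-neighborhood of $[p,q]$ misses $D'$. Suppose that a continuum in the $\eta$-neighborhood of $\Gamma$ joins $B(p,\eta)$ to $B(q,\eta)$ and misses $D'$. Then a path does the same. Close this path with a segment in the $\eta$-neighborhood of $[p,q]$.

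The $\eta$-neighborhoods of $\Gamma$ and of $[p,q]$ are simply connected. So the resulting loop is homotopic to $\partial T$ in the complement of $\{z',z''\}$, and it has different winding numbers around $z'$ and $z''$. This is impossible, since the connected set $D'$ contains both points and misses the loop. The claim is proved, and $z$ is reachable by Lemma \ref{lem-block}.

Theorem C now follows from Proposition \ref{prop-gap} and Theorem A.\qed

\appendix
\section{A phase transition on the boundary}

We prove Theorem D. An orbit can stay near $p'$ for a long time only after it has stayed near $p$ for a comparable time. This is the mechanism of the symbolic examples in \cite[Theorem 1.5]{climenhaga-cyr}.

In the notation of Subsection \ref{subsec-lozi} we now have $\alpha=2$ and $\beta<1/4$. The inclusion $f(\Delta)\subset\Delta$ passes to the limit, so $\Lambda=\overline{W^u(p)}$ is compact. We have $x'=-1/(1+\beta)<-4/5$. The point $fY=\frac1{1-\beta}(-1,1)$ lies on the stable line $x+\beta y=-1$ of $p'$, and its forward orbit stays in $\{x<0\}$. Hence $p'\in\Lambda$.

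\begin{lemma}\label{lem-crisis}
There is $c_3>0$ such that $\mu(\{x>-1/2\})\ge c_3$ for every ergodic measure $\mu\ne\delta_{p'}$ on $\Lambda$.
\end{lemma}

\begin{proof}
Write an orbit of $\Lambda$ as $(x_n,x_{n-1})$, and put $x^-=\max(-x,0)$ and
$$u_n=1+x_n+\beta x_{n-1},\qquad s_n=\frac1{1-\beta}-x_n-2x_{n-1}.$$
A direct computation gives $s_{n+1}=\beta s_n+2ax_n^-$. Since the orbit is bounded,
$$s_0=2a\sum_{k\ge1}\beta^{k-1}x_{-k}^- .$$
Similarly, $u_{n+1}=2u_n$ if $x_n\le0$. If $x_0\ge0$, then
$$u_1=2(1-\beta)s_0+2ax_{-1}\ge(1-2\beta)s_0.$$

Suppose that $x_0\ge0$ and $x_1,\dots,x_n<0$. Since $u_{n+1}=2^nu_1$ is bounded, we get $s_0\lesssim2^{-n}$, and so $x_{-k}^-\lesssim2^{-n}\beta^{-k}$ for $k\ge1$. This run of $n$ negative terms is therefore immediately preceded by a block of at least $c_4n$ terms larger than $-1/2$, where $c_4>0$ is a constant.

Consider the maximal negative runs that contain a term at most $-1/2$. Their preceding blocks are pairwise disjoint, because any two of them are separated by such a term. If $\mu\ne\delta_{p'}$, then all negative runs are almost surely finite. The ergodic theorem gives $\mu(\{x>-1/2\})\ge c_4\,\mu(\{x\le-1/2\})$.
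\end{proof}

By Lemma \ref{lem-crisis}, there is $c_5>0$ such that $\int\ph\,d\mu\le-c_5$ for every ergodic $\mu\ne\delta_{p'}$. Let $\CP_1(t)$ be the supremum of $h_\mu+t\int\ph\,d\mu$ over these measures. It is a finite convex function whose slopes are at most $-c_5$. Moreover $\CP_1(0)>0$, because $q$ is still a transverse homoclinic point of $p$ whose orbit avoids $\{x=0\}$. So $\CP_1$ has a unique zero $t_c$, and $t_c>0$. Since $\CP(t\ph)=\max(0,\CP_1(t))$, Theorem D follows.\qed

\end{document}
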